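\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\newcommand\FF{\mathbf{F}}
\newcommand\ZZ{\mathbf{Z}}
\newcommand\RR{\mathbf{R}}
\newcommand\ex{\mathbf{E}}
\newcommand\pr{\mathbf{P}}
\newcommand\Eta{\mathbf{H}}
\newcommand\II{\mathbf{I}}
\newcommand\eps{\epsilon}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\ark}{ar}
\DeclareMathOperator{\im}{im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Entropy, incidences, and Reed--Solomon codes\\ in small characteristic}
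\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two results are obtained on how graphs of low-degree polynomials meet prescribed sets. First, we prove that every Reed--Solomon code of length $n$, over any field, is list decodable and list recoverable up to capacity with lists of size $e^{o(n)}$. This includes binary extension fields, where polynomial bounds are false. Next, an entropic sum-product argument turns this incidence bound into a bound on the number of biased multilinear relations satisfied by the code. Finally, we answer a question of Sun and Wootters on worst-case Optimal Polynomial Intersection over extension fields: In every fixed characteristic, at every positive rate and every positive density, some polynomial satisfies all but $o(n)$ of the $n$ constraints.
\end{abstract}

\section{Introduction}

The theory of Reed--Solomon codes over prime fields has advanced quickly in the past year, with the discovery that these codes can be list decoded up to capacity~\cite{BCPZZ,Jer} and with new bounds on the leakage resilience of Shamir's secret sharing scheme~\cite{Ngu26,SWb,ZWK}. Much less is understood in small characteristic, where polynomial list sizes and leakage resilience can both fail.

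Let $a_1,\ldots,a_n$ be distinct elements of a field $F$, and let $A_1,\ldots,A_n\subseteq F$. The \emph{agreement} of a polynomial $P\in F[x]$ is
$$\agr(P)=\bigl|\{i: P(a_i)\in A_i\}\bigr|,$$
the number of incidences between its graph and the points $(a_i,y)$ with $y\in A_i$. When the sets are small, one wants to show that few polynomials of degree less than $k$ have large agreement. When they are dense, one wants to show that at least one does.

The first problem is called \emph{list recovery} if $|A_i|\le\ell$, and \emph{list decoding} if $\ell=1$. There are only polynomially many solutions when the agreement exceeds the Johnson bound $\sqrt{\ell kn}$~\cite{GS}, whereas at \emph{capacity}, meaning agreement $k$, there can be $\binom nk$. Over prime fields, Brakensiek, Chen, Putterman, Zhang, and Zheng~\cite{BCPZZ} and Jeronimo~\cite{Jer} closed this gap. In particular, \cite{Jer} gives lists of size $n^{O(1)}$ at agreement $k+\beta n$, for fixed $\beta>0$ and $\ell$. In small characteristic the lists can be superpolynomial~\cite{GR,BKR,Zhu}; see~\cite{AGG} for further lower bounds. To our knowledge, the upper bounds there for arbitrary evaluation points near capacity have remained exponential in $n$.

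Our first result, proved in Section~2, rules out exponential lists over all fields.

\begin{theorem}\label{thmlist}
For all $\beta,\eps>0$ and $\ell\ge1$ there is an $n_0$ such that the following holds for $n\ge n_0$. Let $F$ be any field, let $a_1,\ldots,a_n\in F$ be distinct, let $|A_i|\le\ell$ for all $i$, and let $k\ge1$. Then
$$\bigl|\{P\in F[x]:\deg P<k,\ \agr(P)\ge k+\beta n\}\bigr|\le e^{\eps n}.$$
\end{theorem}

We shall use the theorem in the following dual form.

\begin{corollary}\label{cordual}
Fix $\beta>0$ and $\ell\ge 1$. If $|A_i|\le\ell$ for all $i$ and $t\ge\beta n$, then at most $e^{o(n)}$ vectors $v\in A_1\times\cdots\times A_n$ satisfy $\sum_i v_ia_i^j=0$ for all $0\le j<t$.
\end{corollary}

\begin{proof}
We may assume that $t<n$. Put $w_i=\prod_{j\ne i}(a_i-a_j)$. The solutions in $F^n$ are the vectors $(P(a_i)/w_i)_i$ with $\deg P<n-t$. Apply Theorem~\ref{thmlist} to the sets $w_iA_i$.
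\end{proof}

For example, alternant codes over a fixed alphabet, including Goppa codes, have vanishing rate whenever their designed distance is proportional to their length. For primitive BCH codes this goes back to Lin and Weldon~\cite{LW}.

The second problem is called \emph{Optimal Polynomial Intersection}. Here $F$ is finite, $|A_i|=\rho|F|$, and $k\sim\alpha n$. The Decoded Quantum Interferometry algorithm~\cite{DQI} finds a polynomial whose agreement follows a semicircle law, which for $\rho=1/2$ reads
$$\frac{\agr(P)}n\ge\frac12+\sqrt{\frac\alpha2\Bigl(1-\frac\alpha2\Bigr)}-o(1).$$
Sun and Wootters~\cite[Question~1.2]{SWa} asked for the true value of
\begin{equation}\label{eqopi}
\min_{A_1,\ldots,A_n}\ \max_{\deg P<k}\ \frac{\agr(P)}n .
\end{equation}
For prime fields and $\rho\sim1/2$, they showed that it exceeds the semicircle law when $0.6225\le\alpha<1$ and tends to $1$ when $\alpha\ge0.7496$. Improvements appear in~\cite{HY,SWb}. As far as we know, none of them determines~\eqref{eqopi} at small rates. The method of~\cite{SWa} comes from leakage resilience, which fails over extension fields because of the repair schemes of Guruswami and Wootters~\cite{GW}. Sun and Wootters therefore also asked whether this failure leads to negative results for~\eqref{eqopi} over extension fields.

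Our main result, proved in Section~4, shows that asymptotically it does not. In every fixed characteristic, the quantity~\eqref{eqopi} tends to $1$.

\begin{theorem}\label{thmopi}
For every prime $p$ and all $\alpha,\rho,\eps\in(0,1)$ there is an $n_0$ such that the following holds for $n\ge n_0$. Let $F$ be a finite field of characteristic $p$, let $a_1,\ldots,a_n\in F$ be distinct, let $|A_i|\ge\rho|F|$ for all $i$, and let $\alpha n\le k\le n$. Then a uniformly random polynomial $P$ of degree less than $k$ satisfies
$$\pr\bigl(\agr(P)\ge(1-\eps)n\bigr)\ge\rho^ne^{-\eps n}.$$
\end{theorem}

The proof resembles that of the entropic sum-product theorem of Gavalakis, Goh, and Kontoyiannis~\cite{GGK}. They bound the entropy of a mixed expression $X(Y+Z)$ from above by Shannon-type inequalities. They bound it from below by passing to uniform pieces and counting collisions with an incidence theorem. In Section~3 we compare two estimates for a mixed expression $S_1(Q_1)+\cdots+S_L(Q_L)$. Here the $S_l$ are multilinear relations satisfied by the code, the $Q_l$ are codewords, and Corollary~\ref{cordual} is the incidence bound. Theorem~\ref{thmlist} is itself proved by comparing upper and lower bounds on an entropy.

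Our results are not algorithmic, and we make no attempt to estimate $n_0$. Theorem~\ref{thmopi} does not cover fields whose characteristic grows with $n$. At the end of the paper we show that $\eps n$ cannot be replaced by a small power of $n$ in the list bound or in the number of missed constraints.

\paragraph{Definitions and notation.}
Logarithms are natural. We write $\Eta$ for Shannon entropy and $\II$ for mutual information, and we put $e(t)=e^{2\pi it}$ and $\zeta=\pi^2/6$. Implied constants never depend on $n$, the size of the field, the points $a_i$, or the sets $A_i$. \emph{Ruzsa's covering lemma} states that if $X,B$ are finite nonempty subsets of an abelian group and $|X+B|\le K|B|$, then $X$ is covered by at most $K$ translates of $B-B$.

The \emph{Hasse derivatives} of $P\in F[x]$ are defined by $P(x+T)=\sum_jP^{[j]}(x)T^j$. They satisfy
\begin{equation}\label{eqtaylor}
P^{[j]}(x+T)=\sum_{m\ge0}\binom{j+m}{j}P^{[j+m]}(x)\,T^m .
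\end{equation}
For $G\in F(x)[Y_0,Y_1,\ldots]$ we write $G(P)=G(P^{[0]},P^{[1]},\ldots)\in F(x)$ and $\partial_jG=\partial G/\partial Y_j$. A set of monomials $\mu$ in the $Y_j$, which may include $1$, is \emph{independent} on $\cL\subseteq F[x]$ if the functions $P\mapsto\mu(P)$ on $\cL$ are linearly independent over $F(x)$.

A \emph{cost} is a function $c$ from the nonnegative integers to the positive reals that tends to infinity. The monomial $\mu=\prod_jY_j^{m_j}$ has cost $c(\mu)=\sum_jm_jc(j)$, and $c(\cD)$ is the total cost of a set $\cD$ of monomials. Thus, for a constant $\sigma$, we have $(c+\sigma)(\mu)=c(\mu)+\sigma\deg\mu$. The \emph{weight} of a monomial is its cost for $c(j)=j+1$.

\section{An incidence bound over arbitrary fields}

In this section we prove Theorem~\ref{thmlist}. A \emph{list} is a nonempty set $\cL$ of polynomials of degree less than $k$ and agreement at least $k+\beta n$. Every list is finite. We put
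$$\theta=k/n+\beta\le1\qquad\hbox{and}\qquad\eta=\beta/2 .$$

The idea of using derivatives of $P$, although only its values are prescribed, is due to~\cite{BCPZZ}. In large characteristic, one differential equation satisfied by the list suffices to bound its size. In small characteristic it does not, and we shall show instead that almost every derivative can be eliminated.

Given a list $\cL$, a parameter $\tau>0$, and a cost $c$, define
$$\Psi(c)=\max_{\cD}\Bigl(\log|\cD|-\tau\frac{c(\cD)}{|\cD|}\Bigr),$$
where $\cD$ ranges over nonempty sets of monomials independent on $\cL$. This is the largest value of $\Eta(\mu)-\tau\ex c(\mu)$ for $\mu$ uniform on an independent set. Taking $\cD=\{1\}$ shows that $\Psi(c)\ge0$. The map $\sigma\mapsto\Psi(c+\sigma)$ is convex and nonincreasing.

The following inequality compares the degree of a generalised Wronskian with its orders of vanishing, in the tradition of St\"ohr and Voloch~\cite{SV}.

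\begin{lemma}\label{lemwronskian}
If $1-\eta\le c(j+1)-c(j)\le1$ for all $j$, then
$$\Psi(c+k/n)\le\theta\,\Psi(c+1-\eta)+(1-\theta)\Psi(c)+\log(\ell+1).$$
\end{lemma}

\begin{proof}
Let $\cD$ attain $\Psi(c+k/n)$, and put $M=|\cD|$. Choose $\cB\subseteq\cL$ of size $M$ such that $\Delta=\det(\mu(P))_{\mu\in\cD,P\in\cB}$ is nonzero. Then $\Delta$ is a polynomial of degree at most $k\sum_{\mu\in\cD}\deg\mu$, so
\begin{equation}\label{equpper}
\frac1n\sum_{i=1}^n\frac\tau M\bigl(\ord_{a_i}\Delta+c(\cD)\bigr)\le\log M-\Psi(c+k/n).
\end{equation}

Fix $i$ and put $T=x-a_i$. For $y\in A_i$ let $\cB_y=\{P\in\cB:P(a_i)=y\}$, and let $\cB_*$ be the rest of $\cB$. On $\cB_*$ put $\tilde P=P$ and $c_*=c$. On the other classes put $\tilde P=(P-y)/T$ and $c_y=c+1-\eta$. With $r_m=\tilde P^{[m]}(a_i)$, we have in the two cases
$$P^{[j]}=\sum_{m\ge j}\binom mjr_mT^{m-j}
\qquad\hbox{and}\qquad
P^{[j]}=y\mathbf 1_{j=0}+\sum_{m\ge\max(j-1,0)}\binom{m+1}jr_mT^{m+1-j}.$$
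By the hypothesis on $c$, in every class $y\in A_i\cup\{*\}$ the coefficient of $r_m$ has order at least $c_y(m)-c(j)$ in $T$. The constant term has order at least $-c(j)$. Multiplying out,
$$\mu(P)=\sum_\nu C^y_{\mu\nu}\,\nu(r_0,r_1,\ldots)\qquad(P\in\cB_y),$$
where $C^y_{\mu\nu}\in F[T]$ does not depend on $P$ and has order at least $c_y(\nu)-c(\mu)$.

This writes the matrix of $\Delta$ as the product of $(C^y_{\mu\nu})$ and a block diagonal matrix over $F$. By the Cauchy--Binet formula there are sets $\cN_y$ of $|\cB_y|$ monomials such that $\det(\nu(\tilde P))_{\nu\in\cN_y,P\in\cB_y}$ is nonzero at $a_i$ and
$$\ord_{a_i}\Delta+c(\cD)\ge\sum_yc_y(\cN_y).$$
By the Leibniz rule, $\tilde P^{[m]}$ is an $F(x)$-linear combination of $1,P^{[0]},\ldots,P^{[m]}$, with the same coefficients throughout $\cB_y$. Since $c_y$ is positive and increasing, $\nu(\tilde P)$ is a combination of monomials $\nu'(P)$ with $c_y(\nu')\le c_y(\nu)$. Expanding the determinant by rows gives an independent set of $|\cB_y|$ monomials of total cost at most $c_y(\cN_y)$. Hence $\tau c_y(\cN_y)\ge|\cB_y|\bigl(\log|\cB_y|-\Psi(c_y)\bigr)$.

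The class of a uniform element of $\cB$ has entropy at most $\log(\ell+1)$. So, with $\theta_i=1-|\cB_*|/M$,
$$\frac\tau M\bigl(\ord_{a_i}\Delta+c(\cD)\bigr)\ge\log M-\log(\ell+1)-\theta_i\Psi(c+1-\eta)-(1-\theta_i)\Psi(c).$$
The mean of the $\theta_i$ is at least $\theta$, and $\Psi(c+1-\eta)\le\Psi(c)$. Averaging over $i$ and comparing with~\eqref{equpper} proves the lemma.
\end{proof}

Next we adapt a notion from differential algebra~\cite{Kol}. Call $r\le N$ a \emph{leader} of $\cL$, of \emph{complexity} $N$, if some $G\in F(x)[Y_0,\ldots,Y_N]$ of degree at most $N$ satisfies, for all $P\in\cL$,
$$G(P)=0,\qquad\partial_rG(P)\ne0,\qquad\partial_jG(P)=0\quad(j>r).$$
A leader of $\cL$ is a leader of every sublist, with the same complexity.

\begin{lemma}\label{lemleader}
Let $J\subseteq\{0,\ldots,N\}$. Suppose that a nonzero polynomial of degree at most $N$ in the variables $(Y_j)_{j\in J}$ vanishes on $\cL$. Then $\cL$ can be partitioned into at most $N(N+1)$ lists, each having a leader in $J$ of complexity $N$.
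\end{lemma}

\begin{proof}
Take such a polynomial $G$ of least degree. It is not constant. If all its partial derivatives were zero, then $F$ would have characteristic $p>0$, and $G$ would be a linear relation among $p$th powers of monomials. Raising the entries of a matrix to the $p$th power preserves its rank, so there would be a relation of smaller degree. Hence some $\partial_jG$ is a nonzero polynomial.

Classify $P\in\cL$ by the largest $r$ with $\partial_rG(P)\ne0$. This gives at most $N+1$ lists with leaders in $J$. The polynomial $\partial_jG$ vanishes on the remaining elements, and we finish by induction on the degree.
\end{proof}

Let $h(W)$ be the largest size of an independent set of monomials of weight at most $W$. We bound $h$ by solving for higher derivatives in terms of lower ones, much as in~\cite{Kop}. We use the decreasing convex function $g(v)=-\log(1-e^{-v})$, which satisfies $\int_0^\infty g=\zeta$.

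\begin{lemma}\label{lemrank}
Let $\Lambda$ be a set of leaders of $\cL$ of complexity $N$. Let $\Sigma$ be the set of $j\ge0$ such that $\binom jr=0$ in $F$ for all $r\in\Lambda$. If $\delta>0$ and $|\Sigma\cap[0,t]|\le\delta t+N$ for all $t\ge0$, then
$$\log h(W)\le2\sqrt{\delta\zeta W}+O_{N,\delta}\bigl(\log(W+2)\bigr).$$
\end{lemma}

\begin{proof}
For $r\in\Lambda$ let $G_r$ be a polynomial as in the definition, scaled to have coefficients in $F[x]$. Put $w(j)=\max(j-3N,0)$, and extend $w$ additively to monomials.

Let $j>3N$ with $j\notin\Sigma$. Choose $r\in\Lambda$ with $\binom jr\ne0$, and put $t=j-r>2N$. For $P\in\cL$, substitute $x+T$ for $x$ in $G_r(P)=0$, use~\eqref{eqtaylor}, and take the coefficient of $T^t$. A term $P^{[i+m]}T^m$ of $P^{[i]}(x+T)$ with $m\le t/2$ has $i+m<j$. A term with $m>t/2$ enters only linearly, multiplied by the coefficient of $T^{t-m}$ in $(\partial_iG_r(P))(x+T)$, and this vanishes for $i>r$. Therefore
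\begin{equation}\label{eqeliminate}
\binom jr\,\partial_rG_r\cdot Y_j=E_j\qquad\hbox{on }\cL,
\end{equation}
where each monomial of $E_j$ is a product of at most $N$ variables $Y_{i+m}$, with $i\le N$ and $i+m<j$, and with the $m$'s summing to at most $t$.

Every such monomial $\nu$ has $w(\nu)\le w(j)-1$. This is clear if at most one factor has index above $3N$. If $b\ge2$ factors do, then $w(\nu)\le t-2bN<w(j)$.

Let $D=\prod_{r\in\Lambda}\partial_rG_r$. It vanishes nowhere on $\cL$ and has degree at most $N_1=N(N+1)$. Call $Y_i$ \emph{basic} if $i\le3N$ or $i\in\Sigma$. We claim that $D^{w(j)}Y_j$ agrees on $\cL$ with a polynomial in basic variables, of degree at most $(N_1+N)w(j)+1$, whose monomials have $w\le w(j)$. This is clear for basic $Y_j$. Otherwise, multiply~\eqref{eqeliminate} by $D^{w(j)}/\partial_rG_r$ and use induction on $j$. A monomial $\nu$ of $E_j$ absorbs $D^{w(\nu)}$, and the resulting term has degree at most $N_1(w(j)-w(\nu))+(N_1+N)w(\nu)+N\le(N_1+N)w(j)$. This proves the claim.

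We may assume that $W$ is a positive integer. If $\mu$ has weight at most $W$, then $D^W\mu$ agrees on $\cL$ with a polynomial in basic variables of degree $O_N(W)$ and with $w\le W$. Counting monomials gives, for every $u>0$,
$$\log h(W)\le O_N\bigl(\log(W+2)\bigr)+uW+\sum_{j\in\Sigma,\ j>3N}g\bigl(uw(j)\bigr).$$
By the hypothesis on $\Sigma$, the last sum is at most $\delta\zeta/u+O_{N,\delta}(g(u))$. Take $u=\sqrt{\delta\zeta/W}$.
\end{proof}

We now consider sequences of lists with $n\to\infty$. The parameters $\beta$ and $\ell$ are fixed, but everything else may vary. Fix $\kappa>0$, and call a sequence \emph{large} if $\liminf n^{-1}\log|\cL|\ge\kappa$. A \emph{refinement} is obtained by passing to a subsequence and to sublists.

\begin{lemma}\label{lemlimit}
Every large sequence has a large refinement for which there are $\delta\in[0,1]$ and a set $J$ of nonnegative integers, of lower density at least $\delta$, with the following properties.
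\begin{enumerate}
\item[\rm i)] Each finite set of monomials in $(Y_j)_{j\in J}$ is independent for all large $n$.
\item[\rm ii)] For each $\eps>0$ there is a constant $C_\eps$ such that, for all large $n$ and all $W\ge0$,
$$\log h(W)\le2\sqrt{(\delta+\eps)\zeta W}+C_\eps.$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the characteristic $p$ is constant or tends to infinity, where characteristic zero counts as infinite. Consider $r=0,1,2,\ldots$ in turn. If the current sequence has a large refinement for which $r$ is a leader of bounded complexity, pass to it and put $r$ in a set $\Lambda$. Then take a diagonal sequence, choosing its $t$th term from the $t$th sequence so that $\log|\cL|\ge(\kappa-1/t)n$. This sequence is large, and each $r\in\Lambda$ is eventually a leader of bounded complexity.

Let $J$ be the complement of $\Lambda$. If i) failed, Lemma~\ref{lemleader} and the pigeonhole principle would give a large refinement with a fixed leader in $J$ of bounded complexity. This contradicts the construction.

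Suppose that $p\to\infty$. If $\Lambda$ is empty, take $\delta=1$. If some $r$ lies in $\Lambda$, take $\delta=0$. In that case, for $p>r$, at most $r+rt/p$ integers $j\in[0,t]$ have $\binom jr=0$ in $F$. In both cases ii) follows from Lemma~\ref{lemrank}.

Suppose that $p$ is constant. Let $\Sigma_m$ be the set of $j\ge0$ such that $p$ divides $\binom jr$ for all $r\in\Lambda\cap[0,p^m)$. By Lucas's theorem $\Sigma_m$ has period $p^m$. These sets are nested, so their densities $\delta_m$ decrease to a limit $\delta$. Lemma~\ref{lemrank} again gives ii).

To bound the density of $J$, fix $m$, let $t$ be large, and choose $m'\ge m$ with $t\le p^{m'}<pt$. In $[0,p^{m'})$ the set $\Sigma_{m'}$ is contained in $J$, and it omits at most $(\delta_m-\delta)pt$ elements of $\Sigma_m$. So $J$ has lower density at least $\delta_m-(\delta_m-\delta)p$. Now let $m\to\infty$.
\end{proof}

It remains to show that $\delta=0$ and to deduce that the lists are small. The first step rests on the divergence of a harmonic sum, as does Demailly's construction of jet differentials~\cite{Dem}.

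\begin{proof}[Proof of Theorem~\ref{thmlist}]
If the theorem is false, there is a large sequence for some $\kappa>0$. Refine it as in Lemma~\ref{lemlimit}. Fix $\xi,\eps\in(0,1)$. We let $\tau\to0$, always taking $n$ large in terms of $\tau$. For $\sigma>0$ put
$$c(j)=j-\eta\min(j,\xi/\tau),\qquad\psi(\sigma)=\Psi(c+\sigma),$$
and let $\sigma_0=\tau^{-1/2}$ and $\sigma_1=1+\eta\xi/\tau$. We bound $\psi(\sigma_0)-\psi(\sigma_1)$ from both sides.

An independent set $\cD$ of mean weight $W$ has at least $|\cD|/(W+1)$ elements of weight at most $W+1$. So ii) gives $\log|\cD|\le2\sqrt{(\delta+2\eps)\zeta W}+O_\eps(1)$. Since $c(j)+\sigma_1\ge j+1$ and $c(j)+1\ge(1-\eta)(j+1)$, it follows that
\begin{equation}\label{eqpsione}
\psi(\sigma_1)\le(\delta+2\eps)\zeta/\tau+O_\eps(1)\qquad\hbox{and}\qquad\psi(1)=O(1/\tau).
\end{equation}

For the lower bound on $\psi(\sigma_0)$ we pass to a uniform piece, as in~\cite{GGK,Li}. Let $J'=\{j\in J:j+1\le\tau^{-2}\}$. Choose a monomial $\mu$ in $(Y_j)_{j\in J'}$ with probability $Z^{-1}e^{-\tau(c+\sigma_0)(\mu)}$, where
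$$\log Z=\sum_{j\in J'}g\bigl(\tau c(j)+\sqrt\tau\bigr).$$
Each variable contributes at most $1$ to the mean of $\tau(c+\sigma_0)(\mu)$. By Markov's inequality, one of the finite sets $\{\mu:m\le\tau(c+\sigma_0)(\mu)<m+1\}$ has probability $\gg\tau^2$, and hence size $\gg\tau^2Ze^m$. It is independent by i), so $\psi(\sigma_0)\ge\log Z-O(\log(1/\tau))$. Since $J$ has lower density at least $\delta$ and the summands in $\log Z$ decrease with $j$,
\begin{equation}\label{eqpsizero}
\begin{aligned}
\liminf_{\tau\to0}\tau\psi(\sigma_0)&\ge\delta\int_0^\infty g\bigl(v-\eta\min(v,\xi)\bigr)\,dv\\
&\ge\delta\Bigl(\zeta-\eta\xi\int_\xi^\infty g'(v)\,dv\Bigr)\ge\delta\zeta+\delta\eta\xi\log(1/\xi).
\end{aligned}
\end{equation}
Here we used the convexity of $g$ and the bound $g(\xi)\ge\log(1/\xi)$.

On the other hand, Lemma~\ref{lemwronskian} applied to $c+\sigma$ gives
$$\theta\bigl(\psi(\sigma)-\psi(\sigma+1-\eta)\bigr)\le\psi(\sigma)-\psi(\sigma+k/n)+\log(\ell+1).$$
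For $\sigma\ge\sigma_0$, convexity and~\eqref{eqpsione} give $\psi(\sigma)-\psi(\sigma+1)\le\psi(1)/\sigma=O(\tau^{-1/2})$. Hence, for $0\le b\le1$,
$$\int_{\sigma_0}^{\sigma_1}\bigl(\psi(\sigma)-\psi(\sigma+b)\bigr)\,d\sigma=b\bigl(\psi(\sigma_0)-\psi(\sigma_1)\bigr)+O(\tau^{-1/2}).$$
As $\theta(1-\eta)-k/n\ge\eta$, integration yields
$$\eta\bigl(\psi(\sigma_0)-\psi(\sigma_1)\bigr)\le\sigma_1\log(\ell+1)+O(\tau^{-1/2}).$$
Together with~\eqref{eqpsione} and~\eqref{eqpsizero}, this gives $\delta\eta\xi\log(1/\xi)-2\eps\zeta\le\xi\log(\ell+1)$. Letting $\eps\to0$ and then $\xi\to0$, we conclude that $\delta=0$.

We finish with a separation argument like that of~\cite{RBG}. Put $s=\log|\cL|$ and $D=\lfloor\ell s/\beta\rfloor+1$, and fix $P\in\cL$. There are at most $\ell n$ pairs $(i,y)$ with $y\in A_i$ and $y\ne P(a_i)$. Every other $P'\in\cL$ has $P'(a_i)=y$ for at least $\beta n$ of them, because $P-P'$ has fewer than $k$ roots. Since $(1-\beta/\ell)^D<1/|\cL|$, a random choice shows that there are $D$ such pairs for which $\prod(P'(a_i)-y)$ vanishes at every $P'\in\cL$ other than $P$.

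Now $P'(a_i)=\sum_{j<k}(a_i-x)^jP'^{[j]}(x)$. So this product is an $F(x)$-linear combination of monomials of weight at most $Dn$, and $h(Dn)=|\cL|$. For large $n$ we have $D\le2\ell s/\beta$ and $n\le2s/\kappa$. By ii) with $\delta=0$,
$$s\le4s\sqrt{\eps\zeta\ell/(\beta\kappa)}+C_\eps .$$
For small $\eps$ this bounds $s$, a contradiction.
\end{proof}

\section{A sum-product argument for multilinear forms}

From now on $p$ and $\alpha$ are fixed, and $F$ is a finite field of characteristic $p$. Let $C$ be the space of polynomials of degree less than $k$, where $\alpha n\le k\le n$. The values of a uniform $P\in C$ at any $k$ of the points $a_i$ are independent and uniform. We regard $F$ and $C$ as vector spaces over $\FF_p$.

For a $d$-linear form $T$ with values in $\FF_p$, put
$$\bias(T)=\ex\,e\bigl(T(x_1,\ldots,x_d)/p\bigr)=\pr\bigl(T(\,\cdot\,,x_2,\ldots,x_d)=0\bigr),$$
where the $x_j$ are independent and uniform. Up to normalisation, $\ark(T)=-\log\bias(T)$ is the \emph{analytic rank} of $T$. A nonzero linear form has $\ark(T)=\infty$. Clearly $\ark(-T)=\ark(T)$, and Lovett~\cite{Lov} proved that
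\begin{equation}\label{eqlovett}
\ark(T+T')\le\ark(T)+\ark(T').
\end{equation}
If $d\ge2$ and $T'$ is $(d-1)$-linear, averaging over the first variable shows that
\begin{equation}\label{eqslice}
\ex_x\bias\bigl(T(x,\,\cdot\,)+T'\bigr)\le\bias(T),\qquad\hbox{with equality if }T'=0.
\end{equation}

A tuple $S=(T_1,\ldots,T_n)$ of $d$-linear forms on $F$ induces the form
$$(P_1,\ldots,P_d)\mapsto\sum_{i=1}^nT_i\bigl(P_1(a_i),\ldots,P_d(a_i)\bigr)$$
on $C$. We write $\ark(S)$ for its analytic rank, and $S(Q)$ for the $(d-1)$-linear form obtained by setting $P_1=Q$. A tuple with $\ark(S)=O(n)$ is an approximate relation satisfied by the code. The next proposition says that there are few of these, once forms of small rank on $F$ are disregarded.

\begin{proposition}\label{propcount}
For all $d\ge1$, $M\ge2$, and $K,\eps>0$, there is an $R>0$ such that the following holds for large $n$. Let $U_i^0\subseteq U_i$ be vector spaces of $d$-linear forms on $F$, with $|U_i|\le M$ and $\ark(T)\ge R$ for all $T\in U_i\setminus U_i^0$. Then the tuples $S\in\prod_iU_i$ with $\ark(S)\le Kn$ lie in at most $e^{\eps n}$ cosets of $\prod_iU_i^0$.
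\end{proposition}

The proof compares two estimates for the sums $S_1(Q_1)+\cdots+S_L(Q_L)$. The following lemma supplies the upper bound. Its point is that $\lambda$ does not depend on $L$.

\begin{lemma}\label{lemcover}
For all $M\ge2$ and $K,\gamma>0$ there is a $\lambda$ such that the following holds for large $n$. Let $d\ge2$, let $U_i$ be spaces of $d$-linear forms on $F$ with $|U_i|\le M$, and let $\cS\subseteq\prod_iU_i$ be a nonempty set of tuples with $\ark(S)\le Kn$. Then there are a set $\Omega\subseteq C$ with $|\Omega|\ge e^{-\lambda n}|C|$, and sets $\cS(Q)\subseteq\cS$ with $|\cS(Q)|\ge e^{-5\gamma n}|\cS|$ for $Q\in\Omega$, with this property. For every $L\ge1$ and $Q_1,\ldots,Q_L\in\Omega$, the forms
$$S_1(Q_1)+\cdots+S_L(Q_L),\qquad S_l\in\cS(Q_l),$$
lie in at most $e^{\lambda n}$ translates of $\{T:\ark(T)\le L\lambda n\}$.
\end{lemma}

\begin{proof}
Put $j=\lceil(\log M)/\gamma\rceil$. Let $X_1,\ldots,X_j$ be independent and uniform on $\cS$, and let $Y=X_1+\cdots+X_j\in\prod_iU_i$. By independence and symmetry,
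\begin{equation}\label{eqinfo}
\II(X_1;Y)\le\frac1j\,\II(X_1,\ldots,X_j;Y)=\frac1j\,\Eta(Y)\le\gamma n .
\end{equation}

Write $\im S=\{S(Q):Q\in C\}$. For a space $W$ of $(d-1)$-linear forms on $C$, let
$$B_r(S,W)=\bigl\{Q\in C:\ark(S(Q)-w)\le rn\hbox{ for some }w\in W\bigr\}.$$
These sets are symmetric, and $B_r+B_{r'}\subseteq B_{r+r'}$ by~\eqref{eqlovett}. Put $r_0=jK+1$. If $\ark(S)\le jKn$, then the equality in~\eqref{eqslice} gives
\begin{equation}\label{eqdense}
|B_{r_0}(S,0)|\ge(e^{-jKn}-e^{-r_0n})|C|\ge e^{-r_0n}|C|.
\end{equation}
This applies to $X_1$ and, by~\eqref{eqlovett}, to $Y$.

We first choose $W$ so that enlarging it has little effect. Let $W_t$ be the sum of the images of $t(j-1)$ further independent uniform elements of $\cS$, and put $r_t=2^tr_0$. The numbers $\ex\log|B_{r_t}(X_1,W_t)|$ are nondecreasing in $t$, and by~\eqref{eqdense} they lie in an interval of length $r_0n$. So for some $t\le r_0/\gamma$, the increase from $t$ to $t+1$ is at most $\gamma n$. Write $r=r_t$. By Markov's inequality we can fix a value $W$ of $W_t$ such that, with probability at least $1/2$,
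\begin{equation}\label{eqstable}
|B_{2r}(X_1,W')|\le e^{2\gamma n}|B_r(X_1,W)|,\qquad\hbox{where }W'=W+\im X_2+\cdots+\im X_j .
\end{equation}

Since $X_1=Y-X_2-\cdots-X_j$, we have $B_r(Y,W)+B_r(X_1,W)\subseteq B_{2r}(X_1,W')$. When~\eqref{eqstable} holds, Ruzsa's lemma therefore covers $B_r(Y,W)$ by at most $e^{2\gamma n}$ translates of $B_{2r}(X_1,W)$. For each value $y$ of $Y$, let $P_y,P_y'$ be independent and uniform on $B_r(y,W)$, and put
$$\cS_y=\bigl\{S\in\cS:\pr\bigl(P_y-P_y'\in B_{4r}(S,W)\bigr)\ge e^{-2\gamma n}\bigr\}.$$
The covering and the Cauchy--Schwarz inequality show that $\pr(X_1\in\cS_Y)\ge1/2$. Conditioning on the indicator of this event and using~\eqref{eqinfo}, we obtain
$$\log|\cS|-\gamma n\le\Eta(X_1\mid Y)\le\log2+\frac12\log|\cS|+\frac12\max_y\log|\cS_y| .$$
Fix $y$ with $|\cS_y|\ge e^{-2\gamma n}|\cS|/4$, and define
$$\cS(Q)=\{S\in\cS:Q\in B_{4r}(S,W)\},\qquad\Omega=\{Q\in C:|\cS(Q)|\ge e^{-5\gamma n}|\cS|\}.$$
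Then $\ex|\cS(P_y-P_y')|\ge e^{-4\gamma n}|\cS|/4$, so $\pr(P_y-P_y'\in\Omega)\ge e^{-5\gamma n}$ for large $n$. By~\eqref{eqdense}, each value of $P_y-P_y'$ has probability at most $e^{r_0n}/|C|$. Hence $|\Omega|\ge e^{-(r_0+5\gamma)n}|C|$.

Finally, $W$ is a sum of at most $tj$ images. So~\eqref{eqlovett} and~\eqref{eqslice} give $\ex_{w\in W}\bias(w)\ge e^{-tjKn}$. With $r'=tjK+1$, at least $e^{-r'n}|W|$ elements of $W$ have analytic rank at most $r'n$. By Ruzsa's lemma, $W$ is covered by at most $e^{r'n}$ translates of $\{T:\ark(T)\le2r'n\}$. Each sum in the statement differs from an element of $W$ by a form of analytic rank at most $4Lrn$. Since $r$ and $r'$ are bounded in terms of $M,K,\gamma$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propcount}]
We use induction on $d$. Every linear form on $F$ is $x\mapsto\mathrm{Tr}(vx)$ for a unique $v\in F$. A tuple of these has finite analytic rank exactly when it vanishes on $C$, that is, when $\sum_iv_ia_i^j=0$ for all $j<k$. So the case $d=1$ is Corollary~\ref{cordual}.

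Let $d\ge2$. Suppose that $\cS$ is a set of more than $e^{\eps n}$ tuples with $\ark(S)\le Kn$, lying in distinct cosets. Apply Lemma~\ref{lemcover} with $\gamma=\eps/10$, so that $|\cS(Q)|\ge e^{5\gamma n}$ for $Q\in\Omega$. Put
$$L=\lceil(\lambda+2)/(4\gamma)\rceil\qquad\hbox{and}\qquad\delta=\min(\alpha,\gamma/\log M).$$
Let $R'$ be given by the induction hypothesis with $(d-1,M^L,2L\lambda,1)$ in place of $(d,M,K,\eps)$. None of these constants depends on $R$.

Given $Q_1,\ldots,Q_L\in C$, define a linear map on $U_i^L$ by
$$\Phi_i(T_1,\ldots,T_L)=\sum_{l=1}^LT_l\bigl(Q_l(a_i),\,\cdot\,\bigr).$$
Call $i$ \emph{good} if $\Phi_i$ sends every element of $U_i^L\setminus(U_i^0)^L$ to a form of analytic rank at least $R'$. Suppose for the moment that the $Q_l$ are independent and uniform on $C$. By~\eqref{eqslice} and Markov's inequality, $i$ is bad with probability at most $M^Le^{R'-R}$. Any $\lceil\delta n\rceil\le k$ of these events are independent. If $R$ is large enough, the probability of having at least $\delta n$ bad indices is therefore at most
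$$2^n\bigl(M^Le^{R'-R}\bigr)^{\delta n}<e^{-L\lambda n}.$$
So we can fix $Q_1,\ldots,Q_L\in\Omega$ with fewer than $\delta n$ bad indices.

Let $V_i=\Phi_i(U_i^L)$. Put $V_i^0=\Phi_i((U_i^0)^L)$ for good $i$ and $V_i^0=V_i$ for bad $i$. These spaces satisfy the induction hypothesis. Moreover, $\Phi_i^{-1}(V_i^0)=(U_i^0)^L$ for good $i$, because $R'>0$.

Applying the maps $\Phi_i$ to $(S_1,\ldots,S_L)\in\prod_l\cS(Q_l)$ gives a tuple in $\prod_iV_i$ that induces the form $\sum_lS_l(Q_l)$. Its coset modulo $\prod_iV_i^0$ determines each $S_l$ modulo $U_i^0$ at every good $i$. This leaves at most $M^{\delta n}\le e^{\gamma n}$ choices for each $S_l$. So these tuples meet at least $e^{4\gamma Ln}$ cosets.

By Lemma~\ref{lemcover}, at least $e^{(4\gamma L-\lambda)n}\ge e^{2n}$ of them, lying in distinct cosets, induce forms in a single translate of $\{T:\ark(T)\le L\lambda n\}$. Subtract one of these tuples from all of them. We obtain at least $e^{2n}$ cosets that contain a tuple of analytic rank at most $2L\lambda n$. The induction hypothesis allows only $e^n$.
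\end{proof}

\section{Polynomial intersection in fixed characteristic}

To prove Theorem~\ref{thmopi}, we pass from the indicator functions of the $A_i$ to constants through approximations of decreasing degree. Proposition~\ref{propcount} shows that only a few error terms matter at each step, and giving up a few constraints prevents them from cancelling the main term. Higher-order Fourier analysis was applied to the related leakage problem by Nguyen~\cite{Ngu24}.

A function $\phi:F\to\RR/\ZZ$ is a \emph{phase of degree at most $d$} if $\phi(0)=0$ and all its $(d+1)$-fold additive differences vanish. For $d\ge1$ its $d$-fold difference is a $d$-linear form $T_\phi$ with values in $p^{-1}\ZZ/\ZZ\cong\FF_p$. In terms of the Gowers norms,
\begin{equation}\label{eqweyl}
|\ex\,e(\phi)|^{2^d}\le\|e(\phi)\|_{U^d}^{2^d}=\bias(T_\phi),
\end{equation}
and the same holds for phases on $C$. We need the following results of Tao and Ziegler.

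\begin{theorem}[\cite{TZ}]\label{thmTZ}
Fix $p$, $d\ge1$, and $\eta>0$. The following hold on every finite-dimensional vector space over $\FF_p$, with constants depending only on $p,d,\eta$.
\begin{enumerate}
\item[\rm i)] Phases of degree at most $d$ take values in $p^{-d}\ZZ/\ZZ$.
\item[\rm ii)] If $|f|\le1$ and $\|f\|_{U^{d+1}}\ge\eta$, then $|\ex fe(-\phi)|\gg1$ for some phase $\phi$ of degree at most $d$.
\item[\rm iii)] If $\phi$ has degree at most $d$ and $\|e(\phi)\|_{U^d}\ge\eta$, then $\phi$ is a function of $O(1)$ phases of degree at most $d-1$.
\end{enumerate}
\end{theorem}

Say that $f:F\to[0,1]$ has \emph{type} $(d,M)$ if there is a group $Z$ of at most $M$ phases of degree at most $d$ such that $f(x)$ is determined by $(\phi(x))_{\phi\in Z}$. By i), a function of $O(1)$ such phases has type $(d,O(1))$. A function of type $(0,M)$ is constant.

Let $f=(f_i)$ and $g=(g_i)$ be $n$-tuples of functions $F\to[0,1]$, and let $P$ be uniform on $C$. For $J\subseteq I\subseteq\{1,\ldots,n\}$ put
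\begin{equation}\label{eqcoef}
c_J=\ex\prod_{i\in J}(f_i-g_i)(P(a_i))\prod_{i\in I\setminus J}g_i(P(a_i)).
\end{equation}
We call $g$ a \emph{$(\gamma,K)$-approximation} to $f$ if $|\ex f_i-\ex g_i|\le\gamma$ for all $i$ and, for each $I$, there is a family of at most $e^{\gamma n}$ sets $J$ outside which $\sum|c_J|\le e^{-Kn}$.

\begin{lemma}\label{lemapprox}
Let $\gamma,K>0$, put $s=\lceil3/\alpha\rceil$, and let $n$ be large.
\begin{enumerate}
\item[\rm i)] Every $f$ has a $(\gamma,K)$-approximation by functions of type $(s,O_{\gamma,K}(1))$.
\item[\rm ii)] If the $f_i$ have type $(d,M)$, with $d\ge1$ and $M\ge2$ fixed, then $f$ has a $(\gamma,K)$-approximation by functions of type $(d-1,O_{\gamma,K,d,M}(1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For i), choose $0<\delta<\alpha/3$ so small that at most $e^{\gamma n}$ sets $J$ have size less than $\delta n$. Then choose $0<\eta\le\gamma$ with $2\eta^\delta\le e^{-K}$. Let $g_i$ be the conditional expectation of $f_i$ given a set of phases of degree at most $s$, initially empty. While $\|f_i-g_i\|_{U^{s+1}}>\eta$, add a phase supplied by Theorem~\ref{thmTZ}\,ii). Each step increases $\ex g_i^2$ by a fixed amount, so the process stops after $O_\eta(1)$ steps. Clearly $\ex g_i=\ex f_i$.

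Suppose that $|J|\ge\delta n$. Choose $J'\subseteq J$ of size $\lceil\delta n\rceil\le k/2$, and split $I\setminus J'$ into blocks $I_0,\ldots,I_s$ of size at most $k/2$. For $y\in F^{J'}$, interpolation gives $Q_j(y)\in C$ taking the values $y$ at the points indexed by $J'$ and vanishing at those indexed by $I_j$. In~\eqref{eqcoef} replace $P$ by $P+\sum_jQ_j(y_j)$, with $y_0,\ldots,y_s$ independent and uniform. The factors indexed by $I_j$ do not depend on $y_j$. So $s+1$ applications of the Cauchy--Schwarz inequality remove them and leave the $U^{s+1}$ norm of $\bigotimes_{i\in J'}(f_i-g_i)$ on $F^{J'}$. Thus
$$|c_J|\le\prod_{i\in J'}\|f_i-g_i\|_{U^{s+1}}\le\eta^{\delta n},$$
and these terms sum to at most $e^{-Kn}$.

For ii), let $Z_i$ be the group associated with $f_i$. Each $x\in F$ defines a character $\phi\mapsto e(\phi(x))$ of $Z_i$, and $f_i$ is the pullback of a $[0,1]$-valued function on the dual group. Fourier expansion of that function gives
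$$f_i=\sum_{\phi\in Z_i}b_{i,\phi}\,e(\phi),\qquad|b_{i,\phi}|\le1 .$$
Put $K'=2^d(K+\log M)$. Take $R$ from Proposition~\ref{propcount} with parameters $(d,M,K',\gamma)$, and enlarge it so that $Me^{-R/2^d}\le\gamma$. Let $Z_i^0$ be the subgroup generated by the $\phi\in Z_i$ with $\ark(T_\phi)<R$, and put
$$g_i=\sum_{\phi\in Z_i^0}b_{i,\phi}\,e(\phi).$$
On the dual group this amounts to averaging over the annihilator of $Z_i^0$, so $0\le g_i\le1$. By Theorem~\ref{thmTZ}\,iii), applied to the generators, $g_i$ has type $(d-1,O(1))$. By~\eqref{eqweyl}, $|\ex f_i-\ex g_i|\le\gamma$.

Let $U_i$ and $U_i^0$ be the images of $Z_i$ and $Z_i^0$ under the homomorphism $\phi\mapsto T_\phi$. Its kernel lies in $Z_i^0$, so $\phi\in Z_i^0$ exactly when $T_\phi\in U_i^0$. We have
$$|c_J|\le\sum\Bigl|\ex\,e\Bigl(\sum_i\phi_i(P(a_i))\Bigr)\Bigr|,$$
summed over $(\phi_i)\in\prod_iZ_i$ with $\phi_i=0$ outside $I$ and $\{i:\phi_i\notin Z_i^0\}=J$. By~\eqref{eqweyl}, each term is at most $e^{-\ark(S)/2^d}$, where $S=(T_{\phi_i})_i$. The terms with $\ark(S)>K'n$ contribute at most $M^ne^{-K'n/2^d}=e^{-Kn}$ over all $J$ together. The coset of $S$ modulo $\prod_iU_i^0$ determines $J$. So by Proposition~\ref{propcount}, the other terms occur for at most $e^{\gamma n}$ sets $J$.
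\end{proof}

The last lemma deals with cancellation. Its proof uses a complex-analytic device familiar from Littlewood-type problems and population recovery~\cite{BEK,DST}.

\begin{lemma}\label{lemsparse}
For every $\delta\in(0,1)$ there is a $\gamma>0$ such that the following holds for large $n$. Let $|I|\le n$, and let $(c_J)_{J\subseteq I}$ satisfy $\sum|c_J|\le e^{2\gamma n}\max|c_J|$. Then some $I'\subseteq I$ with $|I\setminus I'|\le2\delta n$ satisfies
$$\Bigl|\sum_{J\subseteq I'}c_J\Bigr|\ge e^{-2\delta n}\max|c_J| .$$
\end{lemma}

\begin{proof}
Normalise so that $\max|c_J|=|c_{J_0}|=1$, and put $u(z)=\sum_Jc_Jz^{|J\triangle J_0|}$. Then $|u(0)|=1$, and $|u|\le e^{2\gamma n}$ on the unit disc. Let $\omega>0$ be the harmonic measure at $0$ of the slit $[1-\delta,1]$ in the slit disc. It depends only on $\delta$. Since $\log|u|$ is subharmonic, there is a $z\in[1-\delta,1]$ with $|u(z)|\ge e^{-2\gamma n/\omega}$.

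Let $B\subseteq I$ contain each element independently with probability $1-z$. Then
$$u(z)=\ex\sum_{J:\ J\cap B=J_0\cap B}c_J .$$
By Chernoff's bound, $\pr(|B|>2\delta n)\le e^{-\delta n/3}$. If $\gamma$ is small, there is therefore a $B$ with $|B|\le2\delta n$ for which the inner sum has modulus at least $e^{-2\gamma n/\omega}/2$. By inclusion--exclusion, this sum is a signed sum of at most $2^{|B|}$ expressions $\sum_{J\subseteq I\setminus B'}c_J$ with $B'\subseteq B$. One of these has modulus at least $2^{-2\delta n-1}e^{-2\gamma n/\omega}$, which exceeds $e^{-2\delta n}$ for small $\gamma$ and large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmopi}]
Put $s=\lceil3/\alpha\rceil$, $\delta=\eps/(4(s+1))$, and $K=1+\log(1/\rho)$. Take $\gamma\le\delta\rho$ small enough for Lemma~\ref{lemsparse}. Let $f^{(s+1)}_i$ be the indicator function of $A_i$. For $d=s,s-1,\ldots,0$, Lemma~\ref{lemapprox} gives a $(\gamma,K)$-approximation $f^{(d)}$ to $f^{(d+1)}$ by functions of type $(d,O(1))$. The $f_i^{(0)}$ are constants, each at least $\rho-(s+1)\gamma\ge\rho e^{-\eps/2}$.

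We show by induction on $d=0,\ldots,s+1$ that there is a set $I$ with $|I|\ge(1-2\delta d)n$ and
\begin{equation}\label{eqinduction}
\ex\prod_{i\in I}f_i^{(d)}(P(a_i))\ge\rho^ne^{-\eps n/2-2\delta dn}.
\end{equation}
For $d=0$ take $I=\{1,\ldots,n\}$. Suppose that~\eqref{eqinduction} holds for some $d\le s$, and form the coefficients~\eqref{eqcoef} with $f=f^{(d+1)}$ and $g=f^{(d)}$. The left side of~\eqref{eqinduction} is $c_\emptyset$, so $c_\emptyset\ge e^{-Kn}$. Hence $\sum|c_J|\le(e^{\gamma n}+1)\max|c_J|$, and Lemma~\ref{lemsparse} supplies a set $I'$. Since all the functions take values in $[0,1]$,
$$\ex\prod_{i\in I'}f_i(P(a_i))\ge\ex\prod_{i\in I'}f_i(P(a_i))\prod_{i\in I\setminus I'}g_i(P(a_i))=\Bigl|\sum_{J\subseteq I'}c_J\Bigr|\ge e^{-2\delta n}c_\emptyset .$$
This completes the induction. At $d=s+1$ we have $|I|\ge(1-\eps)n$, and with probability at least $\rho^ne^{-\eps n}$ we have $P(a_i)\in A_i$ for all $i\in I$.
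\end{proof}

\paragraph{The size of the error terms.}
The classical BCH example (compare~\cite{GR}) limits possible improvements of both theorems. Fix $w\ge2$, let $w$ divide $m$, and let $a_1,\ldots,a_n$ be all the elements of $F=\FF_{2^m}$. Let $E$ be the set of $m$-bit integers with no cyclic run of $w$ ones. Setting every $w$th bit to zero shows that $|E|\ge n^{1-1/w}$. Every element of $E$ is less than $(1-2^{-w})n$, and $E$ is closed under doubling modulo $n-1$.

The polynomials $G=\sum_{j\in E}b_jx^j$ with $b_{2j}=b_j^2$, indices taken modulo $n-1$, map $F$ to $\{0,1\}$. They form a binary space of dimension $|E|$. So with $\ell=2$ and $\beta=2^{-w}$, the list in Theorem~\ref{thmlist} can have at least $2^{n^{1-1/w}}$ elements.

If $\deg P<2^{-w}n$, then $\deg GP\le n-2$, and hence $\sum_iG(a_i)\mathrm{Tr}\,P(a_i)=0$. The vectors $(\mathrm{Tr}\,P(a_i))_i$ thus lie in a binary code of codimension at least $|E|$. A Hamming ball of radius $r$ has at most $(n+1)^r$ points, so some $v\in\FF_2^n$ is at distance at least $|E|/\log_2(n+1)$ from this code. The sets $A_i=\{y:\mathrm{Tr}\,y=v_i\}$ have density $1/2$, and every $P$ misses at least $n^{1-1/w}/\log_2(n+1)$ of them. We expect these examples to have the right form.

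\begin{conjecture}
The bound in Theorem~\ref{thmlist} can be improved to $\exp(O(n^{1-c}))$ for some $c=c(\beta,\ell)>0$. In the setting of Theorem~\ref{thmopi}, some polynomial has agreement $n-O(n^{1-c})$, where $c=c(p,\alpha,\rho)>0$.
\end{conjecture}

\end{document}
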